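\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\nsg}{\trianglelefteq}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Counting solutions to $z=yx^{-1}y$ in subsets of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a subset of density $\alpha$ in a finite group $G$ of odd order contains at least $\exp(-\exp(\log^{O(1)}8\alpha^{-1}))|G|^2$ progressions $(x,xg,xg^2)$. The same bound holds in every finite group provided that no two elements of the set differ by an involution.
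\end{abstract}

\maketitle

\section{Introduction}

In a finite group $G$ which need not be Abelian, the equation $x+z=2y$ can be read either as $xz=y^2$ or as $z=yx^{-1}y$. The solutions of the second equation are the triples $(x,xg,xg^2)$, which we call \textbf{progressions}. They are preserved by left and right translation, whereas the solutions of the first generally are not. Each equation has $|G|^2$ solutions, and the counting form of Roth's theorem, which goes back to Varnavides \cite{Var59}, leads one to ask whether a dense set must contain a positive proportion of them. For the first equation Sanders proved the following.

\begin{theorem}[{\cite[Theorem 1.5]{San17}}]\label{thm.san}
Let $A$ be a subset of density $\alpha$ in a finite group $G$, and suppose that $A$ contains no solution to $xz=y^2$ with $x=z\neq y$. Then $A$ contains at least $\exp(-\exp(\alpha^{-O(1)}))|G|^2$ solutions to $xz=y^2$.
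\end{theorem}

If one only wants a single non-trivial solution then much is now known about both equations. Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLL25}, using an argument of Fox, showed that density $\exp(-\log^{\Omega(1)}|G|)$ suffices for $xz=y^2$. For progressions there are results of Solymosi \cite{Sol13} and Sanders \cite[Theorem 1.4]{San17}, and Sabatini \cite{Sab26} has shown that density $\exp(-\log^{1/6-o(1)}|G|)$ suffices. These arguments work inside a coset of an Abelian or class two subgroup. Such a subgroup may be a vanishingly small part of $G$, so they do not produce a positive proportion of all solutions.

For $xz=y^2$ a positive proportion can also be had from the removal lemma for groups of Kr\'al, Serra and Vena \cite{KSV09}, by treating $y^2$ as a single variable. This is not possible for $z=yx^{-1}y$, where the two copies of $y$ are separated, and the counting results known for progressions concern special classes of groups. For Abelian groups there are the bounds of Kelley and Meka \cite{KM23}. If $|G|$ has no prime factor below a threshold depending on $\alpha$ then one can average over cyclic subgroups. At the other extreme, Gowers \cite{Gow08} asked whether progressions mix in quasirandom groups. This was proved for special linear groups by Tao \cite{Tao13}, for simple groups by Peluse \cite{Pel18}, and in general by Bhangale, Harsha and Roy \cite{BHR22}. As far as we know, no uniform count was available even for $3$-groups.

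We shall prove the counterpart of Theorem \ref{thm.san} for progressions, with a stronger bound.

\begin{theorem}\label{thm.intro}
Suppose that $G$ is a finite group, and $A\subset G$ has density $\alpha>0$ and contains no solution to $z=yx^{-1}y$ with $x=z\neq y$. Then the number of solutions to $z=yx^{-1}y$ in $A$ is at least
\[
\exp(-\exp(\log^{O(1)}8\alpha^{-1}))|G|^2.
\]
\end{theorem}

The hypothesis says that $x^{-1}y$ is never an involution for $x,y\in A$. In particular \emph{every} dense subset of \emph{every} group of odd order contains a positive proportion of all progressions. This seems to be new even without a bound.

The \textbf{$2$-rank} of $G$ is the largest $r$ such that $G$ has a subgroup isomorphic to $(\Z/2\Z)^r$. Our main result makes no assumption on $A$ beyond its size.

\begin{theorem}\label{thm.main}
Suppose that $G$ is a finite group of $2$-rank $r$, and $A\subset G$ has density $\alpha>0$. Then the number of solutions to $z=yx^{-1}y$ in $A$ is at least
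\[
\exp\bigl(-\exp\bigl((r+\log 8\alpha^{-1})^{O(1)}\bigr)\bigr)|G|^2.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm.intro}]
Let $E\leq G$ be isomorphic to $(\Z/2\Z)^r$, where $r$ is the $2$-rank of $G$. If $x$ and $y$ lie in the same left coset of $E$ then $yx^{-1}y=x$, so no such coset contains two elements of $A$. Hence $2^r\leq\alpha^{-1}$, and we apply Theorem \ref{thm.main}.
\end{proof}

The main step is to identify what can prevent progressions from mixing, and this we can do in all finite groups. Put
\[
\Lambda_G(f_1,f_2,f_3):=\E_{x,g\in G}f_1(xg^{-1})f_2(x)f_3(xg).
\]
Write $\gamma(L):=[[L,L],L]$, so that $L/\gamma(L)$ is the largest quotient of $L$ that is nilpotent of class at most two. For $N\nsg G$ write $f_N(x):=\E_{n\in N}f(xn)$.

\begin{theorem}\label{thm.inverse}
Suppose that $G$ is a finite group, $f_1,f_2,f_3:G\to\C$ are bounded by $1$ in modulus, and $|\Lambda_G(f_1,f_2,f_3)|\geq\eta>0$. Then there is $L\nsg G$ such that
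\[
[G:L]\leq\exp(O(\eta^{-56}))\quad\text{and}\quad\E_{x\in G}|(f_2)_{\gamma(L)}(x)|^2\geq\eta^2.
\]
\end{theorem}

A sufficiently quasirandom group is perfect and has no proper subgroup of small index, so there the conclusion is that $|\E f_2|\geq\eta$. In general neither the class nor the shape of the index can be improved.

\begin{example}[Class two is needed]\label{ex.heis}
Let $p$ be an odd prime and $B$ a non-degenerate alternating form on $\F_p^{2n}$. Give $G:=\F_p^{2n}\times\F_p$ the product $(v,t)(v',t')=(v+v',t+t'+B(v,v'))$, and put $\phi(v,t):=\exp(2\pi it/p)$. Then $\Lambda_G(\phi,\overline{\phi}^2,\phi)=1$. However, if $[G:L]<p^n$ then $[L,L]$ is the centre of $G$, and $\overline{\phi}^2$ has mean zero on each of its cosets.
\end{example}

\begin{example}[Exponential index is needed]
Let $S$ be a point stabiliser in the alternating group $G$ of degree $n\geq5$. Then $\Lambda_G(1_S,1_S-n^{-1},1_S)=n^{-2}-2n^{-3}$, and the only $L$ that will do is the trivial subgroup, which has index $n!/2$.
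\end{example}

Two things are left open. First, Behrend's construction \cite{Beh46} shows that the proportion of progressions can be as small as $\exp(-\Omega(\log^2\alpha^{-1}))$, so our bound has one more exponential than one would hope for. It does not improve the bounds for a single progression quoted above.

Secondly, we have not removed the dependence on $r$ in Theorem \ref{thm.main}. To see what this would involve, give $\F_2^n\times\F_2^{\binom n2}$ the product
\[
(v,E)(v',E')=(v+v',E+E'+(v_iv_j')_{i<j}).
\]
The square of $(v,E)$ is $(0,K)$, where $K$ is the clique on the support of $v$. If no two graphs in a family $\mathcal G$ have a clique as their symmetric difference, then $\F_2^n\times\mathcal G$ contains at most a proportion $(n+1)2^{-n}$ of all progressions. A bound independent of $r$ would force such families to have density $o(1)$. Whether they do is a question of Alon \cite{Alo24}, connected with the density polynomial Hales--Jewett conjecture; see \cite{dRDT26}.

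After fixing notation we prove Theorem \ref{thm.inverse} in \S\ref{sec.rep}, turn it into an energy increment in \S\ref{sec.it}, and iterate in \S\ref{sec.main}.

\section{Notation}

All groups are finite, all representations are unitary, and all implied constants are absolute. Functions on $G$ carry the norm $\|f\|_2:=(\E_{x\in G}|f(x)|^2)^{1/2}$. We write $M_d$ for the $d\times d$ complex matrices, $\|P\|:=(\tr P^*P)^{1/2}$ for the Hilbert--Schmidt norm, and $\|P\|_{\op}$ for the operator norm. Commutators are $[a,b]:=a^{-1}b^{-1}ab$. We abbreviate $\Lambda_G(f,f,f)$ to $\Lambda_G(f)$, so that $A$ contains $\Lambda_G(1_A)|G|^2$ progressions.

Given an irreducible representation $\pi$ of dimension $d_\pi$, put $\widehat f(\pi):=\E_xf(x)\pi(x)^*$. With $\pi$ running over the irreducible representations up to equivalence we have
\[
f(x)=\sum_\pi d_\pi\tr(\widehat f(\pi)\pi(x))\quad\text{and}\quad\|f\|_2^2=\sum_\pi d_\pi\|\widehat f(\pi)\|^2.
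\]
For $N\nsg G$ the map $f\mapsto f_N$ is the orthogonal projection onto the functions constant on cosets of $N$. It retains $\widehat f(\pi)$ if $N\leq\ker\pi$ and replaces it by $0$ otherwise. In particular, if $M\leq N$ are both normal in $G$ then
\begin{equation}\label{eqn.pyth}
\|f_M\|_2^2-\|f_N\|_2^2=\|f_M-f_N\|_2^2=\sum_{\pi:\,M\leq\ker\pi,\ N\not\leq\ker\pi}d_\pi\|\widehat f(\pi)\|^2.
\end{equation}

We use Clifford's theorem and the orthogonality relations freely \cite{Isa76}. We also need the following three results.

\begin{theorem}[Jordan; see {\cite[Theorem 14.12]{Isa76}}]\label{thm.jordan}
A finite subgroup of $\mathrm{GL}_k(\C)$ has an Abelian normal subgroup of index at most $\exp(O(k^3))$.
\end{theorem}

\begin{theorem}[Mann {\cite[Theorem B]{Man71}}]\label{thm.mann}
A $2$-group of $2$-rank at most $r$ can be generated by $r^2+r(r+1)/2\leq 2r^2$ elements.
\end{theorem}

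Let $\vartheta(\alpha)$ be the infimum of $\Lambda_Z(1_B)$ over all Abelian groups $Z$ of odd order and all $B\subset Z$ of density at least $\alpha$.

\begin{theorem}[Kelley--Meka]\label{thm.km}
For $\alpha\in(0,1]$ we have $\vartheta(\alpha)\geq\exp(-\log^{O(1)}8\alpha^{-1})$.
\end{theorem}

This is the theorem of \cite{KM23} in the setting of general finite Abelian groups, for which see \cite{BS23,FHHK24}. It is used only as a black box. Bourgain's earlier estimate \cite[Theorem 10.30]{TV06} would already give Theorem \ref{thm.intro} with a bound of the shape $\exp(-\exp(\alpha^{-O(1)}))$.

\section{Representations and subgroups of class two}\label{sec.rep}

The orthogonality relations give $\E_g\tr(P\pi(g)^*)\tr(Q\pi(g))=d_\pi^{-1}\tr(PQ)$, while the corresponding average for two inequivalent representations is zero. Expanding $f_1$ and $f_3$ we find that
\begin{equation}\label{eqn.fourier}
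\Lambda_G(f_1,f_2,f_3)=\sum_\pi d_\pi\,\E_{x\in G}f_2(x)\tr\bigl(\widehat{f_1}(\pi)\pi(x)\widehat{f_3}(\pi)\pi(x)\bigr).
\end{equation}
Accordingly we put
\[
\psi_{P,Q}(x):=\tr(P\pi(x)Q\pi(x))\quad\text{and}\quad\omega(\pi):=\max\{\|\psi_{P,Q}\|_2:\|P\|,\|Q\|\leq1\}.
\]
By the Cauchy--Schwarz inequality $|\psi_{P,Q}|\leq\|P\|\|Q\|$ pointwise, so $\omega(\pi)\leq1$. Example \ref{ex.heis} shows that $\omega(\pi)$ need not be small when $d_\pi$ is large. The aim of this section is to show that groups of class two are essentially the only reason for this.

\begin{proposition}\label{prop.rep}
Suppose that $\pi$ is an irreducible representation of $G$ with $\omega(\pi)\geq\eta>0$. Then there is $L\nsg G$ with $[G:L]\leq\exp(O(\eta^{-56}))$ and $\gamma(L)\leq\ker\pi$.
\end{proposition}

Write $d:=d_\pi$ and let $G$ act on $M_d$ by $T\mapsto\pi(x)T\pi(x)^{-1}$. This representation is equivalent to $\pi\otimes\overline\pi$. For $k\in\N$ let $\mathcal S_k$ be the sum of all its irreducible subspaces of dimension at most $k$. Note that $\mathcal S_k$ contains every $G$-invariant subspace of dimension at most $k$.

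The first step is to show that $\mathcal S_k$ is large. It rests on an estimate for averages of the form $\E_x\sigma(x)T\sigma'(x)$, of the kind used by Austin \cite{Aus16} for corners in quasirandom groups.

\begin{lemma}\label{lem.small}
Suppose that $\omega(\pi)\geq\eta>0$ and put $k:=\lceil2^9\eta^{-8}\rceil$. Then $\dim\mathcal S_k\geq d^2/k$.
\end{lemma}

\begin{proof}
Take $\|P\|,\|Q\|\leq1$ with $\|\psi_{P,Q}\|_2\geq\eta$. We begin by discarding the large singular values of $P$. Let $E$ be the spectral projection of $P^*P$ for the eigenvalues exceeding $4/(\eta^2d)$, so that $\tr E\leq\eta^2d/4$. We have $|\psi_{PE,Q}(x)|\leq\|E\pi(x)Q\|$, and by Schur's lemma
\[
\E_x\|E\pi(x)Q\|^2=\frac{\tr E}{d}\|Q\|^2\leq\frac{\eta^2}{4}.
\]
Thus $P_1:=P(I-E)$ has $\|\psi_{P_1,Q}\|_2\geq\eta/2$ and $\|P_1\|_{\op}^2\leq4/(\eta^2d)$.

Put $U:=\pi\otimes\overline\pi$ and $\Psi:=P_1\otimes\overline{P_1}$, so that $\|\Psi\|\leq1$ and $\|\Psi\|_{\op}\leq4/(\eta^2d)$. Since $\|Q\otimes\overline Q\|\leq1$ we have
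\begin{equation}\label{eqn.tensor}
\frac{\eta^2}{4}\leq\|\psi_{P_1,Q}\|_2^2=\E_x\tr\bigl(\Psi U(x)(Q\otimes\overline Q)U(x)\bigr)\leq\|\E_xU(x)\Psi U(x)\|.
\end{equation}
Decompose $U$ as an orthogonal sum of irreducible representations $\sigma_j$, with dimensions $d_j$ and projections $E_j$. Let $\Psi_{ij}$ be the corresponding blocks of $\Psi$. The $(i,j)$ block of $\E_xU(x)\Psi U(x)$ is $\E_x\sigma_i(x)\Psi_{ij}\sigma_j(x)$. By the orthogonality relations this vanishes unless $\sigma_j\cong\overline{\sigma_i}$. In that case, in orthonormal bases for which $\sigma_j=\overline{\sigma_i}$, it is the transpose of $\Psi_{ij}$ divided by $d_j$. So in either case its norm is at most $\|\Psi_{ij}\|/d_j$, and (\ref{eqn.tensor}) gives
\[
\frac{\eta^4}{16}\leq\sum_j\frac{\|\Psi E_j\|^2}{d_j^2}\leq\frac{\|\Psi\|^2}{k^2}+\|\Psi\|_{\op}^2\sum_{j:\,d_j\leq k}d_j\leq\frac1{k^2}+\frac{16\dim\mathcal S_k}{\eta^4d^2}.
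\]
As $k^{-2}\leq\eta^4/32$, it follows that $\dim\mathcal S_k\geq2^{-9}\eta^8d^2\geq d^2/k$.
\end{proof}

Jordan's theorem makes any one constituent of $\mathcal S_k$ Abelian on a subgroup of bounded index. The difficulty is that there may be about $d^2$ constituents, and $d$ is unbounded. We shall use multiplication in $M_d$ to show that dealing with one of them splits a positive proportion of the whole of $M_d$. The device of passing to a subgroup on which representations must split comes from the work of Isaacs and Passman \cite{IP65} on groups with bounded character degrees. The last step in the next proof is Gallagher's lemma \cite[Corollary 6.17]{Isa76}.

\begin{lemma}\label{lem.step}
Suppose that $H\nsg G$ and $\sigma$ is a representation of $G$ of dimension at most $k$. Then there is $H_1\nsg G$, contained in $H$ with index at most $\exp(O(k^3))$, such that
\begin{enumerate}
\item $\sigma(H_1)$ is Abelian;
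\item if $\sigma'$ is an irreducible constituent of $\sigma|_H$, and $\tau$ is a representation of $H$ of dimension at most $k$ with $\tau|_{H_1}$ irreducible, then $\sigma'\otimes\tau$ is an irreducible representation of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm.jordan} to $\sigma(G)$, and let $N$ be the intersection of $H$ with the preimage of the resulting Abelian normal subgroup. Put $K:=H\cap\ker\sigma$. Then $K\leq N$ are normal in $G$, and $[H:N]\leq\exp(O(k^3))$. The group $N/K$ is isomorphic to a finite group of diagonal matrices of size at most $k$, so it is Abelian and generated by $k$ elements. Define $H_1$ by requiring $H_1/K$ to be the group of $k!$-th powers in $N/K$. Then $H_1\nsg G$ and $[N:H_1]\leq(k!)^k$, and the first conclusion holds.

Now let $\tau$ be as in the second conclusion. We claim that $\tau|_K$ is irreducible. The Abelian group $N/K$ acts by conjugation on the commutant of $\tau(K)$. The commutant is therefore spanned by non-zero operators $T$ for which there is a character $\lambda$ of $N/K$ with
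\[
\tau(n)T\tau(n)^{-1}=\lambda(n)T\quad\text{for all }n\in N.
\]
The kernel of such a $T$ is $N$-invariant and $\tau|_N$ is irreducible, so $T$ is invertible. Taking determinants gives $\lambda^{\dim\tau}=1$, so $\lambda$ is trivial on $H_1$. Hence $T$ commutes with $\tau(H_1)$ and is a scalar, which proves the claim.

Since $\sigma'$ is trivial on $K$, the claim shows that an operator commuting with $\sigma'\otimes\tau$ has the form $T'\otimes I$. Then $T'$ commutes with $\sigma'$, and so it is a scalar.
\end{proof}

The next lemma may be compared with Neumann's theorem \cite{Neu89} that a group with many commuting pairs is bounded-by-Abelian-by-bounded.

\begin{lemma}\label{lem.class}
Suppose that $\dim\mathcal S_k\geq d^2/k$. Then there is $L\nsg G$ with $[G:L]\leq\exp(O(k^7))$ and $\gamma(L)\leq\ker\pi$.
\end{lemma}

\begin{proof}
For $H\leq G$ let $n(H)\leq d^2$ be the number of summands when $M_d$ is decomposed into irreducible $H$-modules.

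Suppose that $H\nsg G$ and $[H,H]$ acts non-trivially on $\mathcal S_k$. Then there is a $G$-irreducible subspace $\mathcal V\subset M_d$ of dimension at most $k$, affording $\sigma$ say, with $\sigma(H)$ non-Abelian. By Clifford's theorem the irreducible constituents of $\sigma|_H$ all have the same dimension, which must be at least $2$. Let $H_1$ be given by Lemma \ref{lem.step}. We shall show that
\begin{equation}\label{eqn.count}
n(H_1)\geq n(H)+\frac{d^2}{2k^4}.
\end{equation}

Call an irreducible $H$-module \textbf{fragile} if it is reducible over $H_1$. To prove (\ref{eqn.count}) it is enough to find an $H$-submodule of $M_d$ which is a direct sum of at least $d^2/(2k^4)$ fragile modules. Write $\mathcal S_k=\mathcal W\oplus\mathcal W'$, where the irreducible $H$-summands of $\mathcal W'$ are fragile and those of $\mathcal W$ are not. All of these summands have dimension at most $k$. If $\dim\mathcal W'\geq d^2/(2k)$ then $\mathcal W'$ will do, so we may assume that $\dim\mathcal W\geq d^2/(2k)$.

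Let $\mathcal V\mathcal W$ be the span of the products $TY$ with $T\in\mathcal V$ and $Y\in\mathcal W$. As an $H$-module it is a quotient of $\mathcal V\otimes\mathcal W$. By Lemma \ref{lem.step} this tensor product is a direct sum of \emph{irreducible} modules $\sigma'\otimes\tau$ of dimension at most $k^2$. Each of them is fragile, because $\sigma'(H_1)$ is Abelian and $\dim\sigma'\geq2$. Hence $\mathcal V\mathcal W$ is a direct sum of fragile modules of dimension at most $k^2$.

Take a basis $T_1,\dots,T_m$ of $\mathcal V$. The common kernel of the $T_i$ is a proper $\pi(G)$-invariant subspace of $\C^d$, so it is zero. Thus $Y\mapsto(T_1Y,\dots,T_mY)$ is an injection of $\mathcal W$ into $(\mathcal V\mathcal W)^m$, and
\[
\dim\mathcal V\mathcal W\geq\frac{\dim\mathcal W}{k}\geq\frac{d^2}{2k^2}.
\]
This proves (\ref{eqn.count}).

Starting from $G$ we can take such a step at most $2k^4$ times. We arrive at $H\nsg G$ of index at most $\exp(O(k^7))$ for which $D:=[H,H]$ fixes $\mathcal S_k$ pointwise. In other words, $\mathcal S_k$ lies in the commutant $\mathcal C$ of the algebra $\mathcal B$ spanned by $\pi(D)$.

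Since $D\nsg G$, Clifford's theorem says that $\pi|_D$ is the sum of $t$ inequivalent irreducible representations, with a common dimension $a$ and a common multiplicity $e$. Then $d=tae$, $\dim\mathcal B=ta^2$ and $\dim\mathcal C=te^2$, whence
\[
\dim\mathcal B=\frac{d^2}{\dim\mathcal C}\leq\frac{d^2}{\dim\mathcal S_k}\leq k.
\]
But $\mathcal B$ is $G$-invariant, so $\mathcal B\subset\mathcal S_k\subset\mathcal C$. It follows that $\mathcal B$ is commutative, that is $a=1$, and that $t\leq k$. So $\pi(D)$ acts by scalars on each of the $t$ isotypic components of $\pi|_D$, and $G$ permutes these components. Let $L$ be the intersection of $H$ with the kernel of this permutation action. Then $L\nsg G$ and $[H:L]\leq k!$. Finally, $\pi(L)$ commutes with $\pi(D)$, which contains $\pi([L,L])$.
\end{proof}

Proposition \ref{prop.rep} follows on combining Lemmas \ref{lem.small} and \ref{lem.class}.

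\begin{proof}[Proof of Theorem \ref{thm.inverse}]
We have $\sum_\pi d_\pi\|\widehat{f_1}(\pi)\|\|\widehat{f_3}(\pi)\|\leq\|f_1\|_2\|f_3\|_2\leq1$. By (\ref{eqn.fourier}) there are $\pi$ and $\|P\|,\|Q\|\leq1$ with $|\E_xf_2(x)\psi_{P,Q}(x)|\geq\eta$, and in particular $\omega(\pi)\geq\eta$. Let $L$ be given by Proposition \ref{prop.rep}. The subgroup $\gamma(L)$ is normal in $G$ and $\psi_{P,Q}$ is constant on its cosets, so
\[
\eta\leq|\E_x(f_2)_{\gamma(L)}(x)\psi_{P,Q}(x)|\leq\|(f_2)_{\gamma(L)}\|_2.\qedhere
\]
\end{proof}

\section{The iteration lemmas}\label{sec.it}

We want to compare $\Lambda_G(f)$ with $\Lambda_G(f_{\gamma(G)})$. Theorem \ref{thm.inverse} deals with the middle term of the progression. When $|G|$ is odd the two outer terms then take care of themselves, because squaring is a bijection. Lemma \ref{lem.common} below is needed only for groups of even order.

Say that a group is \textbf{$R$-narrow} if each of its $2$-subgroups can be generated by $R$ elements. This passes to subgroups and quotients. By Theorem \ref{thm.mann}, a group of $2$-rank $r$ is $2r^2$-narrow.

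Say that a group is \textbf{tame} if it is the direct product of a group of odd order and a $2$-group of class at most two. Subgroups and direct products of tame groups are tame, so every group $H$ has a smallest normal subgroup $\kappa(H)$ with tame quotient. Both $\kappa(H)$ and $\gamma(H)$ are characteristic in $H$. Groups of class at most two are tame, and we have
\begin{equation}\label{eqn.mono}
\kappa(H)\leq\gamma(H),\qquad\text{and}\qquad\kappa(L)\leq\kappa(H),\ \ \gamma(L)\leq\gamma(H)\ \text{ whenever }L\leq H.
\end{equation}

\begin{lemma}\label{lem.tame}
Suppose that $G$ is tame, $N:=\gamma(G)$, and $f:G\to\C$. Then $\Lambda_G(f,f_N,f)=\Lambda_G(f_N)$.
\end{lemma}

\begin{proof}
Write $G=G_1\times G_2$ with $|G_1|$ odd and $G_2$ of class at most two, so that $N\leq G_1$. The elements of a coset $gN$ have the same component in $G_2$, and squaring is injective on $G_1$. Hence squaring is a bijection from $gN$ to $g^2N$. Averaging over $g$ within cosets of $N$, and then doing the same for $u$, we get
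\[
\E_{u,g}f(u)f_N(ug)f(ug^2)=\E_{u,g}f(u)f_N(ug)f_N(ug^2)=\E_{u,g}f_N(u)f_N(ug)f_N(ug^2).\qedhere
\]
\end{proof}

The subgroups given by Proposition \ref{prop.rep} vary with $\pi$, and their intersection may have unbounded index. In a narrow group, however, one subgroup of bounded index makes all of these representations tame at once.

\begin{lemma}\label{lem.common}
Suppose that $G$ is $R$-narrow, $I\geq2$, and $\mathcal F$ is a set of irreducible representations of $G$. Suppose also that for each $\pi\in\mathcal F$ there is $L_\pi\nsg G$ with $[G:L_\pi]\leq I$ and $\gamma(L_\pi)\leq\ker\pi$. Then there is $L\nsg G$ with
\[
[G:L]\leq2^{R^2}I^{R\log_2I}\quad\text{and}\quad\kappa(L)\leq\ker\pi\ \text{ for all }\pi\in\mathcal F.
\]
\end{lemma}

\begin{proof}
Passing to a quotient we may assume that $\bigcap_{\pi\in\mathcal F}\ker\pi$ is trivial, and we must then find a tame normal subgroup of the stated index. The normal subgroup $J:=\bigcap_{\pi\in\mathcal F}L_\pi$ has class at most two.

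Put $m:=\lfloor\log_2I\rfloor$. Let $S_0$ be a Sylow $2$-subgroup of $G$, and let $S_{j+1}:=\Phi(S_j)$ be the Frattini subgroup of $S_j$. Then $[S_j:S_{j+1}]\leq2^R$. The image of $S_0$ in $G/L_\pi$ has order at most $2^m$, so $S_m\leq L_\pi$ for every $\pi\in\mathcal F$. Hence $S_m\leq J$, and the $2$-part of $|G/J|$ is at most $2^{Rm}$.

Suppose that $J\leq H\nsg G$ and $|H/J|$ is even. Choose $h\in H\setminus J$ with $h^2\in J$, and $\pi\in\mathcal F$ with $h\notin L_\pi$. Then $H\cap L_\pi$ contains $J$, and its index in $H$ is even and at most $I$. Starting from $G$, at most $Rm$ such steps bring us to $H\nsg G$ with $J\leq H$, $[G:H]\leq I^{Rm}$ and $|H/J|$ odd.

Let $J_2$ be the Sylow $2$-subgroup of the nilpotent group $J$. It is normal in $G$, and is a Sylow $2$-subgroup of $H$. Let $L$ be the kernel of the conjugation action of $H$ on $J_2/\Phi(J_2)$, which is a vector space of dimension at most $R$ over $\F_2$. Then $J_2\leq L\nsg G$ and $[H:L]\leq2^{R^2}$. By the Schur--Zassenhaus theorem $J_2$ has a complement of odd order in $L$. This complement acts trivially on $J_2/\Phi(J_2)$, and hence on $J_2$, since the action is coprime (see \cite[Chapter 3]{Isa08}). So $L$ is the direct product of $J_2$ and the complement, and is tame.
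\end{proof}

We can now prove the dichotomy that drives the argument.

\begin{proposition}\label{prop.dich}
Suppose that $G$ is $R$-narrow, $f:G\to[0,1]$, and $\epsilon\in(0,1]$. Then
\begin{enumerate}
\item either $|\Lambda_G(f)-\Lambda_G(f_{\gamma(G)})|\leq3\epsilon$;
\item or there is $L\nsg G$ with $[G:L]\leq\exp(O((R+1)^2\epsilon^{-112}))$ and
\[
\|f_{\kappa(L)}\|_2^2+\|f_{\gamma(L)}\|_2^2\geq\|f_{\kappa(G)}\|_2^2+\|f_{\gamma(G)}\|_2^2+\epsilon^2.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Write $K:=\kappa(G)$ and $N:=\gamma(G)$. By (\ref{eqn.pyth}) and (\ref{eqn.mono}), neither of the two norms decreases on replacing $G$ by a normal subgroup $L$. For the second case it is therefore enough to increase the square of one of them by $\epsilon^2$.

Let $\mathcal F$ be the set of $\pi$ with $\omega(\pi)\geq\epsilon$, and put
\[
\Sigma:=\sum_{\pi\in\mathcal F:\,K\not\leq\ker\pi}d_\pi\|\widehat f(\pi)\|^2.
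\]
By Proposition \ref{prop.rep} we may apply Lemma \ref{lem.common} to $\mathcal F$ with $I=\exp(O(\epsilon^{-56}))$. The resulting $L$ has acceptable index, and $\|f_{\kappa(L)}\|_2^2\geq\|f_K\|_2^2+\Sigma$ by (\ref{eqn.pyth}). If $\Sigma\geq\epsilon$ then we are in the second case. Otherwise (\ref{eqn.fourier}) gives
\begin{equation}\label{eqn.outer}
|\Lambda_G(f)-\Lambda_G(f_K,f,f_K)|\leq\sum_{\pi:\,K\not\leq\ker\pi}d_\pi\|\widehat f(\pi)\|^2\omega(\pi)\leq\epsilon+\Sigma\leq2\epsilon.
\end{equation}

Next suppose that $|\Lambda_G(f_K,f-f_N,f_K)|\geq\epsilon$. Since $|f-f_N|\leq1$, Theorem \ref{thm.inverse} gives $L\nsg G$ of acceptable index with $\|(f-f_N)_{\gamma(L)}\|_2\geq\epsilon$. As $\gamma(L)\leq N$, the function inside the norm is $f_{\gamma(L)}-f_N$, and by (\ref{eqn.pyth}) we are again in the second case. We may therefore assume that
\begin{equation}\label{eqn.middle}
|\Lambda_G(f_K,f,f_K)-\Lambda_G(f_K,f_N,f_K)|\leq\epsilon.
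\end{equation}

Finally, $f_K$ and $f_N$ are functions on the tame group $G/K$, and $\gamma(G/K)=N/K$. By Lemma \ref{lem.tame} we have $\Lambda_G(f_K,f_N,f_K)=\Lambda_G(f_N)$. Together with (\ref{eqn.outer}) and (\ref{eqn.middle}) this puts us in the first case.
\end{proof}

When the first case holds we are left to count in a group of class two. Here we use Baer's construction \cite{Bae38}, as extended to groups of even order by Sabatini \cite{Sab26}, who also uses Mann's theorem to control the loss. We include the details.

\begin{lemma}\label{lem.baer}
Suppose that $G$ is $R$-narrow and of class at most two, and $f:G\to[0,1]$ has mean at least $\beta>0$. Then
\[
\Lambda_G(f)\geq4^{-R}(\beta/2)^3\,\vartheta(3^{-R}\beta/2).
\]
\end{lemma}

\begin{proof}
Let $G_0$ be the set of elements $u^2c$ with $u\in G$ and $c$ central. It is a normal subgroup, since $G$ is Abelian modulo its centre. The quotient $G/G_0$ is an elementary Abelian $2$-group, so $[G:G_0]\leq2^R$.

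For $a=u^2c$ and $b=v^2c'$ in $G_0$ put
\[
\langle a,b\rangle:=[u,v]^2=[a,v]=[u,b].
\]
The last two expressions show that this does not depend on the choice of $u$ or $v$, that it is multiplicative in each argument, and that it is trivial when either argument is central. Its values are central, and
\[
\langle a,a\rangle=1,\qquad\langle b,a\rangle=\langle a,b\rangle^{-1},\qquad\langle a,b\rangle^2=[a,b].
\]
Define $a\oplus b:=ab\langle a,b\rangle^{-1}$. Since $ab=ba[a,b]$ this operation is commutative. Both bracketings of $a_1\oplus a_2\oplus a_3$ equal
\[
a_1a_2a_3\langle a_1,a_2\rangle^{-1}\langle a_1,a_3\rangle^{-1}\langle a_2,a_3\rangle^{-1}.
\]
Hence $Z:=(G_0,\oplus)$ is an Abelian group with the same powers and inverses as $G_0$, and $y\oplus x^{-1}\oplus y=yx^{-1}y$. Thus $Z$ and $G_0$ have the same progressions.

If $a,b\in G_0$ have $a^2=b^2=1$ then $[a,b]=\langle a^2,b\rangle=1$. These elements therefore form an elementary Abelian $2$-subgroup of $G$, and there are at most $2^R$ of them. It follows that $Z\cong Z_1\times\prod_{i=1}^s\Z/n_i\Z$ with $|Z_1|$ odd and $s\leq R$.

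Choose $t\in G$ with $\E_{a\in G_0}f(ta)\geq\beta$. The set $B:=\{a\in G_0:f(ta)\geq\beta/2\}$ has density at least $\beta/2$ in $Z$. Using the representatives $\{0,\dots,n_i-1\}$, regard $B$ as a subset of
\[
Z':=Z_1\times\prod_{i=1}^s\Z/(2n_i+1)\Z.
\]
This is a group of odd order with $|Z|\leq|Z'|\leq3^R|Z|$. A solution to $x+z=2y$ in $B\subset Z'$ is a solution over the integers in each of the last $s$ coordinates, and hence a solution in $Z$. So $B$ contains at least $\vartheta(3^{-R}\beta/2)|G_0|^2$ progressions. Their left translates by $t$ are progressions in $G$ on which $f\geq\beta/2$, and the lemma follows.
\end{proof}

\section{Proof of the main result}\label{sec.main}

It remains to iterate Proposition \ref{prop.dich}. We only need progressions within one coset of the final subgroup, so we follow a single coset at each stage. Adding a multiple of the density to the energy ensures that $A$ stays dense on it.

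\begin{proof}[Proof of Theorem \ref{thm.main}]
Put $R:=2r^2$, so that $G$ and all its subgroups and their quotients are $R$-narrow. Define $\epsilon$ by
\[
6\epsilon:=4^{-R}(\alpha/4)^3\,\vartheta(3^{-R}\alpha/4).
\]
For $t\in G$ and $H\leq G$ let $f^{t,H}:H\to\{0,1\}$ be the function $h\mapsto1_A(th)$, and put
\[
\Theta(t,H):=\|(f^{t,H})_{\kappa(H)}\|_2^2+\|(f^{t,H})_{\gamma(H)}\|_2^2+4\alpha^{-1}\E_{h\in H}f^{t,H}(h),
\]
where the norms are taken on $H$. We always have $\Theta(t,H)\leq2+4\alpha^{-1}\leq6\alpha^{-1}$.

We start with $t_0:=1_G$ and $H_0:=G$, for which $\Theta(t_0,H_0)\geq4$. Given $t_i$ and $H_i$, apply Proposition \ref{prop.dich} to the group $H_i$ and the function $f:=f^{t_i,H_i}$. In the first case we stop. In the second we obtain $L\nsg H_i$ with
\[
\E_{s\in H_i}\Theta(t_is,L)=\|f_{\kappa(L)}\|_2^2+\|f_{\gamma(L)}\|_2^2+4\alpha^{-1}\E_{h\in H_i}f(h)\geq\Theta(t_i,H_i)+\epsilon^2.
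\]
We put $H_{i+1}:=L$ and choose $t_{i+1}\in t_iH_i$ with $\Theta(t_{i+1},H_{i+1})\geq\Theta(t_i,H_i)+\epsilon^2$.

The process stops after at most $6\alpha^{-1}\epsilon^{-2}$ steps, at a pair $(t,H)$ say. Since $(R+1)^2\alpha^{-1}\leq4^R\alpha^{-1}\leq\epsilon^{-1}$, we have
\[
[G:H]\leq\exp\bigl(O((R+1)^2\alpha^{-1}\epsilon^{-114})\bigr)\leq\exp(O(\epsilon^{-115})).
\]
Write $f:=f^{t,H}$. We have $\Theta(t,H)\geq4$, and the two norms contribute at most $2$, so $f$ has mean at least $\alpha/2$. Applying Lemma \ref{lem.baer} to $f_{\gamma(H)}$, viewed as a function on $H/\gamma(H)$, gives $\Lambda_H(f_{\gamma(H)})\geq6\epsilon$. Because the process stopped, it follows that $\Lambda_H(f)\geq3\epsilon$.

Progressions are preserved by left translation, so the number of them in $A\cap tH$ is at least
\[
3\epsilon|H|^2\geq\exp(-O(\epsilon^{-115}))|G|^2.
\]
By Theorem \ref{thm.km} we have $\epsilon\geq\exp(-(r+\log8\alpha^{-1})^{O(1)})$, and this gives the stated bound.
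\end{proof}

\begin{thebibliography}{FHHK24}

\bibitem[Alo24]{Alo24}
N.~Alon. Graph-codes. \emph{European J. Combin.}, 116:103880, 2024.

\bibitem[Aus16]{Aus16}
T.~Austin. Ajtai--Szemer\'edi theorems over quasirandom groups. In \emph{Recent trends in combinatorics}, pages 453--484. Springer, 2016.

\bibitem[Bae38]{Bae38}
R.~Baer. Groups with abelian central quotient group. \emph{Trans. Amer. Math. Soc.}, 44:357--386, 1938.

\bibitem[Beh46]{Beh46}
F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Nat. Acad. Sci. U.S.A.}, 32:331--332, 1946.

\bibitem[BHR22]{BHR22}
A.~Bhangale, P.~Harsha, and S.~Roy. Mixing of 3-term progressions in quasirandom groups. In \emph{ITCS 2022}, LIPIcs 215, pages 20:1--20:9, 2022.

\bibitem[BS23]{BS23}
T.~F. Bloom and O.~Sisask. The Kelley--Meka bounds for sets free of three-term arithmetic progressions. \emph{Essent. Number Theory}, 2:15--44, 2023.

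\bibitem[dRDT26]{dRDT26}
N.~de Rancourt, P.~Dodos, and K.~Tyros. Uniformity of extremal graph-codes. 2026, arXiv:2602.03298.

\bibitem[FHHK24]{FHHK24}
Y.~Filmus, H.~Hatami, K.~Hosseini, and E.~Kelman. Sparse graph counting and Kelley--Meka bounds for binary systems. In \emph{FOCS 2024}.

\bibitem[Gow08]{Gow08}
W.~T. Gowers. Quasirandom groups. \emph{Combin. Probab. Comput.}, 17(3):363--387, 2008.

\bibitem[IP65]{IP65}
I.~M. Isaacs and D.~S. Passman. A characterization of groups in terms of the degrees of their characters. \emph{Pacific J. Math.}, 15:877--903, 1965.

\bibitem[Isa76]{Isa76}
I.~M. Isaacs. \emph{Character theory of finite groups}. Academic Press, 1976.

\bibitem[Isa08]{Isa08}
I.~M. Isaacs. \emph{Finite group theory}. American Mathematical Society, 2008.

\bibitem[JLL$^+$25]{JLL25}
M.~Jaber, Y.~P. Liu, S.~Lovett, A.~Ostuni, and M.~Sawhney. Quasipolynomial bounds for the corners theorem. 2025, arXiv:2504.07006.

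\bibitem[KM23]{KM23}
Z.~Kelley and R.~Meka. Strong bounds for 3-progressions. In \emph{FOCS 2023}, arXiv:2302.05537.

\bibitem[KSV09]{KSV09}
D.~Kr\'al, O.~Serra, and L.~Vena. A combinatorial proof of the removal lemma for groups. \emph{J. Combin. Theory Ser. A}, 116(4):971--978, 2009.

\bibitem[Man71]{Man71}
A.~Mann. Generators of 2-groups. \emph{Israel J. Math.}, 10:158--159, 1971.

\bibitem[Neu89]{Neu89}
P.~M. Neumann. Two combinatorial problems in group theory. \emph{Bull. London Math. Soc.}, 21:456--458, 1989.

\bibitem[Pel18]{Pel18}
S.~Peluse. Mixing for three-term progressions in finite simple groups. \emph{Math. Proc. Cambridge Philos. Soc.}, 165:279--286, 2018.

\bibitem[Sab26]{Sab26}
L.~Sabatini. Progression-free sets in class 2 and arbitrary finite groups. 2026, arXiv:2611.14464.

\bibitem[San17]{San17}
T.~Sanders. Solving $xz=y^2$ in certain subsets of finite groups. \emph{Q. J. Math.}, 68:243--273, 2017.

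\bibitem[Sol13]{Sol13}
J.~Solymosi. Roth-type theorems in finite groups. \emph{European J. Combin.}, 34(8):1454--1458, 2013.

\bibitem[Tao13]{Tao13}
T.~Tao. Mixing for progressions in nonabelian groups. \emph{Forum Math. Sigma}, 1:e2, 2013.

\bibitem[TV06]{TV06}
T.~Tao and V.~H. Vu. \emph{Additive combinatorics}. Cambridge University Press, 2006.

\bibitem[Var59]{Var59}
P.~Varnavides. On certain sets of positive density. \emph{J. London Math. Soc.}, 34:358--360, 1959.

\end{thebibliography}

\end{document}
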